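\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\rH{\mathrm{H}}
\newcommand\rS{\mathrm{S}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
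\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Rational curves and Beauville--Voisin filtrations]{Rational curves and Beauville--Voisin filtrations on very general hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Beauville--Voisin filtration on the zero-cycles of a projective hyper-K\"ahler manifold is expected to come from coisotropic subvarieties with constant cycle leaves. On moduli spaces of sheaves on a K3 surface, such subvarieties can be compared through the surface, by work of Voisin, Shen--Yin--Zhao and Li--Zhang. We compare them on a very general polarized hyper-K\"ahler manifold of any deformation type with $b_2\geq 6$: any two of the same codimension carry the same classes of points. In particular, all Lagrangian constant cycle subvarieties define the same zero-cycle. This follows from a B\'ezout theorem for rational curves, which shows for instance that any two Lagrangian subvarieties are joined by a connected union of rational curves.
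\end{abstract}

\subjclass[2020]{14J42; 14C15; 14C25}
\keywords{Beauville--Voisin filtration, rational curves, hyper-K\"ahler}

\maketitle

\section{Introduction}

All points that lie on rational curves in a projective K3 surface have the same class in $\CH_0$. This is the canonical zero-cycle of Beauville and Voisin \cite{BV04}. On a projective hyper-K\"ahler manifold $X$ of dimension $2n$, it should be the first step of a filtration opposite to the conjectural Bloch--Beilinson filtration. Voisin's candidate \cite{Voi16} is
$$\rS_i\CH_0(X)=\left<x\in X \mid \dim O_x\geq n-i\right>,$$
where $O_x$ is the set of points rationally equivalent to $x$.

Subvarieties will be closed and irreducible. We call a subvariety $Z\subset X$ of codimension $k$ a \emph{Voisin subvariety} if it is swept out by $k$-dimensional constant cycle subvarieties. Such a $Z$ is coisotropic, and no subvariety of larger dimension is swept out in this way \cite[Theorem 1.3]{Voi16}. Voisin conjectures that they exist for all $k\leq n$. For them to give a canonical filtration, one also needs different Voisin subvarieties of the same codimension to carry the same classes. On a K3 surface this holds because ample curves meet all other curves. In higher dimension even two Lagrangian subvarieties can be disjoint when the Picard number is one, as are the two fixed components of the involutions studied in \cite{FMOS22}.

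For Hilbert schemes of points, Voisin compared all large orbits with the standard ones \cite{Voi15,Voi16}. For moduli spaces of stable objects on a K3 surface, Shen, Yin and Zhao \cite{SYZ20} constructed Voisin subvarieties, and Li and Zhang \cite{LZ22} proved that the resulting filtration is $\rS_\bullet$. See \cite{Vi20} for other descriptions and \cite{Maz26} for twisted sheaves. Uniruled divisors were compared by Charles, Mongardi and Pacienza \cite{CMP24}, and Lin \cite{Lin20} constructed a canonical class from a Lagrangian fibration. Apart from the case of divisors, these arguments use a surface or a fibration, and a very general polarized $X$ has neither. Our main result is

\begin{theorem}\label{mainthm}
Let $(X,h)$ be a very general polarized hyper-K\"ahler manifold of dimension $2n\geq 4$ with $b_2(X)\geq 6$. Let $Z\subset X$ be a Voisin subvariety of codimension $k$, where $1\leq k\leq n$, and let $W\subset X$ be any coisotropic subvariety of codimension at most $k$. Then every point of $Z$ is rationally equivalent to a point of $W$. In particular:
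\begin{enumerate}[\rm(1)]
\item all Lagrangian constant cycle subvarieties of $X$ lie in a single orbit, so the degree map is injective on $\rS_0\CH_0(X)$;
\item the image of $\CH_0(Z)$ in $\CH_0(X)$ depends only on $k$, and these images decrease as $k$ grows.
\end{enumerate}
\end{theorem}

The bound on $b_2$ holds for all known deformation types. The theorem does not assert that Voisin subvarieties exist; Remark \ref{rem:open} says what remains open. We do show that once one exists, those of the same codimension are Zariski dense (Corollary \ref{cor:dense}).

The rational equivalences come from rational curves. Let $q$ be the Beauville--Bogomolov form. Call a subvariety $Z$ of dimension $d\geq n$ \emph{wide} if
$$\int_Z\alpha^n h^{d-n}\neq 0\quad\text{for some }\alpha\in \rH^2(X,\CC)\text{ with }q(\alpha)=0.$$
Complete intersections of dimension at least $n$ are wide, and so are all coisotropic subvarieties of a very general $X$ (Lemma \ref{lem:wide}). We say that two subsets of $X$ are \emph{joined} if the image of some stable map of genus zero meets both.

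\begin{theorem}\label{mainthm2}
Let $(X,h)$ be as in Theorem \ref{mainthm} and let $1\leq k\leq n$. Let $T$ be a subvariety of the Hilbert scheme of $X$ whose general member is a $k$-dimensional subvariety, and suppose that its members $F_t$ sweep out a wide subvariety. Let $W$ be a wide subvariety of dimension $2n-k$. Then every $F_t$ is joined to $W$. Moreover, given a closed subset $W'\subsetneq W$, the general $F_t$ is joined to $W\setminus W'$.

In particular, any two Lagrangian subvarieties of $X$ are joined.
\end{theorem}

To prove this we specialize $X$ to a manifold $X_0$ of Picard number three with a large automorphism group. By moving a uniruled divisor with automorphisms, we find a rational curve on $X_0$ that meets the two limit subvarieties and is rigid under these conditions. It does not deform to $X$, because its class is not proportional to $h$. We correct the class by attaching further rational curves, in such a way that rigidity is kept.

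Deforming reducible rational curves from a fibre of higher Picard number is a classical idea for K3 surfaces \cite{MM83,BHT11}, used in higher dimension in \cite{CMP24}. Our choice of $X_0$ adapts \cite{AV17}, and the dynamical input is due to Amerik and Cantat \cite{AC25}. We use two results from recent preprints: the hyper-K\"ahler SYZ conjecture \cite{OAI26,EM26}, which was established earlier for the known deformation types, and the absence of multiple fibres in codimension one \cite{KOS26,KV26}.

\section{Rational curves on a special fibre}

Let $\cX\to S$ be a smooth projective family of polarized hyper-K\"ahler manifolds with $b_2\geq6$ over a smooth irreducible base, such that $S\to\Def(\cX_s,h)$ is a submersion at every point. For instance, $S$ may be an open subset of a Hilbert scheme. The family is defined over a countable algebraically closed field $k_0\subset\CC$. By a \emph{very general} member we mean $X=\cX_s$, where $s$ is generic over $k_0$ and the Hodge group of $h^\perp\subset \rH^2(X,\QQ)$ is $\SO(h^\perp)$. We write $\sigma$ for the symplectic form, and $\perp$ on tangent spaces refers to $\sigma$.

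For a subvariety $Z\subset X$ of dimension $d$, the polynomial $P_Z(\alpha)=\int_Z\alpha^d$ is a Hodge tensor, so it is a polynomial in $q(\alpha,h)$ and $q(\alpha)$. Hence, if $d\geq n$, there is a constant $c_Z$ with
\begin{equation}\label{eq:wide}
\int_Z\alpha^nh^{d-n}=c_Z\,q(\alpha,h)^n\quad\text{whenever }q(\alpha)=0,
\end{equation}
and $Z$ is wide exactly when $c_Z\neq0$.

\begin{lemma}\label{lem:wide}
Every coisotropic subvariety $Z\subset X$ is wide.
\end{lemma}
\begin{proof}
Let $k$ be the codimension of $Z$. For $x\in h^\perp$ write $P_Z(ah+x)=\sum_j c_ja^{2n-k-2j}q(x)^j$. The form $\sigma^{n-k+1}$ vanishes on $Z$, so taking $x=\sigma+\bar\sigma$ gives $c_j=0$ for $j>n-k$. Thus $q(\alpha,h)^k$ divides $P_Z$. On the other hand $\alpha^{n+1}=0$ when $q(\alpha)=0$ \cite{Ver96}. So the derivatives of $P_Z$ of order less than $n-k$ vanish on the quadric, and $q(\alpha)^{n-k}$ divides $P_Z$. Comparing degrees, we get
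$$P_Z(\alpha)=c\,q(\alpha,h)^kq(\alpha)^{n-k},$$
with $c\neq 0$ because $P_Z(h)>0$. For isotropic $\alpha$, the coefficient of $a^{n-k}$ in $P_Z(\alpha+ah)$ is then $2^{n-k}c\,q(\alpha,h)^n$.
\end{proof}

\begin{proposition}\label{prop:special}
There is a fibre $X_0=\cX_{s_0}$ such that $N=\NS(X_0)$ has rank three and contains a nonzero isotropic class, the ample cone of $X_0$ is its positive cone, and the image of $\Aut(X_0)$ in $\mathrm O(N)$ has finite index.
\end{proposition}
\begin{proof}
The walls of the K\"ahler cone are orthogonal to MBM classes \cite{AV15}, and there is an integer $C$ such that all primitive MBM classes in our deformation type satisfy $-C\leq q<0$ \cite{AV20}. Put $\Lambda=\rH^2(X,\ZZ)$. Choose a prime $p\equiv-1 \pmod{8\,C!\,q(h)}$ that does not divide the discriminant of $\Lambda$. By quadratic reciprocity, $q(h)$ is a nonzero square modulo $p$, while $-1,\dots,-C$ are nonsquares.

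Modulo $p$, the lattice $h^\perp$ is nondegenerate of rank at least five, so it contains a totally isotropic plane. Lift a basis of this plane to $e_p,f_p\in h^\perp\otimes\ZZ_p$ with $q(e_p)=-p^2q(h)$, using Hensel's lemma. Choose independent $e_\infty,f_\infty\in h^\perp\cap \rH^{1,1}(X,\RR)$ with $q(e_\infty)=-p^2q(h)$. By Meyer's theorem and weak approximation for quadrics, there are $e,f\in h^\perp\otimes\QQ$ that are close to these vectors at $p$ and at $\infty$, with $q(e)=-p^2q(h)$.

Let $N=\Lambda\cap\langle h,e,f\rangle_\QQ$. It has signature $(1,2)$, and $ph+e$ is isotropic. The vectors $h,e,f$ form a basis of $N\otimes\ZZ_p$, and $q(ah+be+cf)\equiv a^2q(h)\pmod p$. So $N$ contains no MBM class. There are periods orthogonal to $N$ close to that of $X$. As $N^\perp$ has rank at least three, a very general one gives a fibre $X_0$ with $\NS(X_0)=N$. Its K\"ahler cone is the positive cone. A subgroup of finite index in $\mathrm O(N)$ extends, by the identity on $N^\perp$, to monodromy operators preserving this cone. These are induced by automorphisms by the Torelli theorem \cite[Theorem 1.3]{Mar11}.
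\end{proof}

Fix such an $X_0$, and let $\Gamma$ be any subgroup of finite index in $\Aut(X_0)$. The Zariski closure of its image in $\mathrm O(N_\RR)$ contains $\SO(N_\RR)$. By a \emph{ray} we mean a rational isotropic ray on the boundary of the ample cone, or a generator $L$ of it. Rays are dense in this boundary. We shall use the following facts.

\begin{enumerate}[(F1)]
\item A multiple of each ray $L$ defines a Lagrangian fibration $\pi=\pi_L:X_0\to B$ \cite{OAI26,EM26}. It is equidimensional, and the restriction of $\rH^2(X_0,\QQ)$ to a smooth fibre has rank one (see \cite{HM22}). Let $B^\circ$ be the set of smooth points of $B$ over which $\pi$ is smooth. For $b\in B^\circ$, let $A_b=\pi^{-1}(b)$. We identify $\ker d\pi$ at all points of the torus $A_b$ with a single vector space $V_b$.

\item There is $g\in\Gamma$ which acts on $N$ as a nontrivial unipotent fixing $L$. After passing to a power, $g$ acts by translation on each $A_b$, and the Betti map of this translation is generically of maximal rank \cite{AC25} (see also \cite{Bak22}). Explicitly, over a small ball $U\subset B^\circ$ there is a real analytic trivialization $\pi^{-1}(U)=U\times\TT$, with $\TT=\RR^{2n}/\ZZ^{2n}$, whose constant sections are holomorphic and in which $g(b,z)=(b,z+a(b))$. In the induced complex splitting $T_bB\oplus V_b$ of the tangent spaces,
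\begin{equation}\label{eq:shear}
dg^m(\xi,\eta)=(\xi,\ \eta+m\tau_b\xi),\qquad \tau_b=da_b:T_bB\to V_b.
\end{equation}
The complex linear map $\tau_b$ is invertible on a subset $B^\flat\subset B^\circ$ that is open and dense in the Euclidean topology.

\item $X_0$ contains a uniruled prime divisor $D$. Indeed, if $B\setminus B^\circ$ had codimension at least two, then $\pi^{-1}(B^\circ)$ and $B^\circ$ would be simply connected, so $R^1\pi_*\QQ$ would be constant on $B^\circ$. This contradicts the global invariant cycle theorem. So the discriminant contains a divisor. The fibre over a general point of this divisor is not multiple \cite{KOS26,KV26}. Hence its components are uniruled, by the classification of Hwang and Oguiso \cite[Theorems 1.3 and 1.4]{HO09}.
\end{enumerate}

A subvariety $Y\subset X_0$ of dimension $d$ is \emph{horizontal for $L$} if it dominates the base of $\pi_L$. Equivalently, $d\geq n$ and $\int_YL^nh^{d-n}\neq0$. The rays lie on an irreducible conic, so this holds for all but finitely many rays once it holds for one. In that case we call $Y$ \emph{horizontal}. By the Fujiki relation, $D$ is horizontal.

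The $\Gamma$-orbit of a horizontal subvariety is Zariski dense. Otherwise some horizontal component $Y$ of its closure has dimension $d<2n$ and is invariant under a subgroup of finite index. Then $\int_Y\alpha^d$ is a multiple of $q(\alpha)^{d/2}$ on $N$. So $\int_Y(aL+h)^d$ has degree $d/2<n$ in $a$, which contradicts horizontality.

\begin{lemma}\label{lem:holonomy}
Let $M$ be $X_0$, or $X_0\times X_0$ with the diagonal action of $\Gamma$. Let $G$ be $\Sp_{2n}(\CC)$ or $\Sp_{2n}(\CC)^2$ accordingly. Let $\cK$ be a Zariski closed $\Gamma$-invariant subset of a fibre product of Grassmann bundles of $T_M$. Then the fibre of $\cK$ over a general point of $M$ is $G$-invariant.
\end{lemma}
\begin{proof}
Embed the fibre product in $\PP(E)$ for a tensor bundle $E$. Let $I\subset\Sym^dE^\vee$ be the saturated subsheaf of forms that vanish on the generic fibre of $\cK$. For $d$ large it cuts out the general fibre. The class $c_1(I)\in\NS(M)$ is $\Gamma$-invariant, hence zero. For a Ricci-flat metric, $\Sym^dE^\vee$ is Hermite--Einstein of slope zero, so $I$ is a parallel subbundle \cite[Chapter V, \S8]{Kob87}. It is therefore invariant under the holonomy group, whose Zariski closure is $G$.
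\end{proof}

Choose a component of the space of genus zero stable maps to $X_0$ that sweeps out $D$ and whose general member is a map from $\PP^1$ birational onto its image. Let $R$ be a smooth dense open subset of its reduction which consists of such maps and meets no other component. Let $P\to R$ be the universal curve and $u:P\to X_0$ the evaluation map. The form $u^*\sigma$ is pulled back from $R$. So the general curve is tangent to the kernel of $\sigma|_D$, which has rank one. It follows that $u$ is generically finite and $\dim R=2n-2$.

Let $P^\circ\subset P$ be the open set where $u$ is an immersion. For $p\in P^\circ$, let $v_p\in T_{u(p)}X_0$ be a nonzero tangent vector of the curve at $p$. Then $du(T_pP)=v_p^\perp$. The variety
$$Q=\{(p,p')\in P^\circ\times_RP^\circ\mid p\neq p'\}$$
has dimension $2n$ and is immersed in $X_0\times X_0$. Its tangent spaces have the form
\begin{equation}\label{eq:plane}
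\Pi=\{(w,w')\in v^\perp\oplus v'^\perp\mid \varphi(w\bmod v)=w'\bmod v'\},
\end{equation}
where $v,v'$ are nonzero vectors and $\varphi:v^\perp/v\to v'^\perp/v'$ is a symplectic isomorphism. Let $\Omega\to X_0\times X_0$ be the bundle of all subspaces of this form. Each fibre is a single orbit of $\Sp_{2n}(\CC)^2$. We write $\gamma R$ and $\gamma Q$ for the translates by an automorphism $\gamma$.

\begin{proposition}\label{prop:density}
\begin{enumerate}[\rm(1)]
\item Let $E\subset T_xX_0$ and $E'\subset T_yX_0$ have dimensions $k$ and $2n-k$, with $1\leq k\leq n$. Then a general $\Pi\in\Omega_{(x,y)}$ satisfies $\Pi\cap(E\oplus E')=0$.
\item Let $\pi:X_0\to B$ be as in {\rm(F1)}. For very general $(b,b')\in B\times B$, the tangent spaces of the $\gamma Q$, $\gamma\in\Gamma$, at points of $A_b\times A_{b'}$ are Zariski dense in $\Omega|_{A_b\times A_{b'}}$.
\end{enumerate}
\end{proposition}
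\begin{proof}
For (1), take $v\notin E\cup E^\perp$ and $v'\notin E'\cup E'^\perp$. Then $E\cap v^\perp$ and $E'\cap v'^\perp$ embed in $v^\perp/v$ and $v'^\perp/v'$, with dimensions $k-1$ and $2n-k-1$. The symplectic group is transitive on lines, so by Kleiman's theorem a general $\varphi$ makes these two subspaces complementary.

For (2), note that the $\Gamma$-orbit of $D$ is dense. By Lemma \ref{lem:holonomy}, the directions $d\gamma(v_p)$ are therefore Zariski dense in $\PP(T_{X_0})$. View $\PP(T_{X_0})$ as the exceptional divisor of the blow-up of $X_0\times X_0$ along the diagonal, and take the Zariski closure in this blow-up of the off-diagonal part of $\bigcup_\gamma\gamma Q$. Letting $p'$ tend to $p$, we see that this closure contains the exceptional divisor. None of its components lies in that divisor, so it is the whole blow-up. Thus $\bigcup_\gamma\gamma Q$ is dense in $X_0\times X_0$. By Lemma \ref{lem:holonomy} again, the tangent spaces of the $\gamma Q$ are dense in $\Omega$.

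By (1), a general $\Pi$ projects isomorphically to the tangent space of $B\times B$. So we keep density in $\Omega$ if we discard the $\gamma Q$ that do not dominate $B\times B$. The remaining tangent spaces are then dense in the generic fibre of $\Omega\to B\times B$. All these varieties are defined over a countable field, and density is preserved by field extension. This gives density in a very general fibre.
\end{proof}

The next lemma supplies the curves that we shall attach. Let $\pi$ and $g$ be as in (F2). For $b\in B^\flat$, call $\xi\in T_bB$ \emph{admissible} if every orbit of the flow $\CC\tau_b\xi$ on $A_b$ passes through a point $u(p)$, $p\in P^\circ$, with $\sigma(\tau_b\xi,v_p)\neq0$. The inequality says that the orbit is transverse to the branch of $D$ at $p$. Transverse intersections are stable and $A_b$ is compact, so admissibility is an open condition on $(b,\xi)$. It depends only on the line spanned by $\xi$.

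\begin{lemma}\label{lem:teeth}
Suppose that $D$ dominates $B$.
\begin{enumerate}[\rm(1)]
\item For $b$ in a dense open subset $B^\sharp\subset B^\flat$, all $\xi\in T_bB$ outside finitely many complex hyperplanes are admissible.
\item Let $\phi:\Delta\to X_0$ be a holomorphic disc such that $d\pi(\phi'(0))$ is admissible. Then the number of $z\in\Delta$ for which there is $p\in P^\circ$ with
$$\phi(z)=g^m(u(p)),\qquad \sigma(\phi'(z),dg^m(v_p))\neq0$$
tends to infinity as $|m|\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For general $b$, the map $\pi\circ u$ is a submersion on $P^\circ$ over $b$, and $u(P^\circ)\cap A_b$ is dense in $D\cap A_b$. This divisor is ample by (F1), so no nonzero vector field on $A_b$ is tangent to it. Hence there are $p_1,\dots,p_n\in P^\circ$ over $b$ such that the hyperplanes $v_{p_i}^\perp\cap V_b$ have zero intersection. Since $\PP(V_b)$ is compact, there is $\epsilon>0$ such that $\xi$ is admissible whenever the orbits of $\CC\tau_b\xi$ are $\epsilon$-dense in $A_b$.

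Take a nonnegative continuous function of mean one on $\TT$ supported in the $\epsilon$-ball, and approximate it within $1/3$ by a trigonometric polynomial. Suppose that none of the nontrivial characters in this polynomial is trivial on a given subtorus. Then the function has positive mean on every coset, so the subtorus is $\epsilon$-dense. Thus if $\xi$ is not admissible, the line $\CC\tau_b\xi$ lies in one of finitely many real hyperplanes of $V_b$. Each of these has a unique maximal complex subspace, which is a complex hyperplane.

(2) For $z_0$ near $0$, the vector $\xi=d\pi(\phi'(z_0))$ is admissible at $b=\pi(\phi(z_0))$. Consider the holomorphic maps $w\mapsto g^{-m}\phi(z_0+w/m)$. By (F2), every sequence $|m|\to\infty$ has a subsequence along which they converge, uniformly on compact subsets of $\CC$, to a map $w\mapsto x-w\tau_b\xi$ with $x\in A_b$. The limit meets $u(P^\circ)$ transversally, hence so do the maps close to it. So for all large $|m|$ there is a point $z$ as required in any given neighbourhood of $z_0$. Now use as many distinct points $z_0$ as desired.
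\end{proof}

\section{Proof of the main theorems}

We first check that the nodes we are going to create cannot be smoothed inside $X_0$.

\begin{lemma}\label{lem:node}
Let $f$ be a genus zero stable map to $X_0$. Suppose that the derivatives $v,v'$ of $f$ along the two branches at a node satisfy $\sigma(v,v')\neq0$. Then this node persists in every deformation of $f$ in $X_0$ over a disc.
\end{lemma}
\begin{proof}
Otherwise the total space has local equation $xy=s^e$ with $e\geq1$, where $s$ is the parameter of the disc. Extend the map to a neighbourhood of $0$ in $\CC^3$. Write the pull-back of $\sigma$ as $a\,dx\wedge dy+b\,dx\wedge ds+c\,dy\wedge ds$, so that $a(0)\neq 0$. Its restriction to the surface is
$$(es^{e-1}a+xb-yc)\,\frac{dx}{x}\wedge ds.$$
This vanishes, since a $\PP^1$-bundle over a punctured disc has no nonzero holomorphic two-form. Substitute $y=s^e/x$ and expand the function in parentheses in powers of $x$. Its constant term is $es^{e-1}a(0)+O(s^e)\neq0$, a contradiction.
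\end{proof}

\begin{proposition}\label{prop:comb}
Let $1\leq k\leq n$. Let $(F_t)_{t\in T_0}$ be a flat family of subschemes of $X_0$ over a projective scheme, with supports of pure dimension $k$, whose union has a horizontal component. Let $W_0\subset X_0$ be a closed subset of pure dimension $2n-k$ with a horizontal component, and let $W_0'$ be a closed subset of smaller dimension. Then there are $t\in T_0$ and a genus zero stable map $f:(C,p,p')\to X_0$ such that
\begin{enumerate}[\rm(1)]
\item $f(p)\in F_t$ and $f(p')\in W_0\setminus W_0'$;
\item $f$ is isolated among the two-pointed stable maps to $X_0$ satisfying {\rm(1)};
\item $f_*[C]$ is dual under $q$ to a positive multiple of $h$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a component $Y$ of the total space $\{(t,x)\mid x\in F_t\}$ whose image $Z_0\subset X_0$ is horizontal, and a horizontal component $W_1$ of $W_0$. We use reduced structures throughout. After shrinking $Y$, we may assume that it is smooth and that $F_t$ is smooth at $x$ for $(t,x)\in Y$, with tangent space varying algebraically. We identify curve classes with elements of the dual lattice $N^\vee\subset N_\QQ$ by means of $q$. Let $\beta$ be the class of the curves in $R$.

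\medskip\noindent\emph{Step 1: three auxiliary fibrations.}
Choose rays $L_1,L_2,L_3$ such that $h$ lies in the interior of the cone they span, $Z_0$ and $D$ are horizontal for each $L_j$, and $q(\beta,L_j)>0$. The last two conditions exclude only finitely many rays. Let $\pi_j:X_0\to B_j$ and $g_j$ be as in (F1) and (F2). The logarithm of $g_j$ on $N_\QQ$ has the form $x\mapsto q(x,L_j)\nu-q(x,\nu)L_j$, with $q(\nu,L_j)=0$ and $q(\nu)<0$. Therefore
\begin{equation}\label{eq:classes}
g_j^m\beta+g_j^{-m}\beta=2\beta+m^2e_j,
\end{equation}
where $e_j\in N^\vee$ is a positive multiple of $L_j$. Choose an integer $\mu>0$ with $\mu N^\vee\subset\bigoplus_j2\ZZ e_j$. From now on, $\Gamma$ is the subgroup of $\Aut(X_0)$ that acts trivially on $N^\vee/\mu N^\vee$. It need not contain the $g_j$.

\medskip\noindent\emph{Step 2: the main fibration.}
We claim that there is a ray $L$ for which $Z_0$ and $W_1$ are horizontal and such that $\pi=\pi_L$ satisfies
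\begin{equation}\label{eq:transverse}
\ker d_x\pi\cap T_xF_t=0,\qquad \ker d_x\pi\cap\ker d_x\pi_j=0\quad(j=1,2,3)
\end{equation}
for general $(t,x)\in Y$.

Consider $L_1,L_2,L_3$ and the finitely many rays for which $Z_0$ or $W_1$ is not horizontal. Let $\Sigma$ consist of those among them for which $Z_0$ meets the preimage of $B^\circ$. To a general $(t,x)\in Y$ attach the tuple formed by $T_xF_t$ and the spaces $\ker d_x\pi_{L'}$, $L'\in\Sigma$. All of them have dimension at most $n$, so a general Lagrangian subspace meets each of them trivially.

The $\Gamma$-orbit of $Z_0$ is dense. Fix a ray $L_0$ and apply Lemma \ref{lem:holonomy} to the closure of the $\Gamma$-translates of these tuples. We find that the translate of some tuple by some $\gamma\in\Gamma$ lies over the open set $B^\circ$ of $\pi_{L_0}$, and that all its members meet $\ker d\pi_{L_0}$ trivially. Then $\pi=\pi_{L_0}\circ\gamma$ satisfies \eqref{eq:transverse}. Its ray is not in $\Sigma$, although $Z_0$ meets $\pi^{-1}(B^\circ)$. So $Z_0$ and $W_1$ are horizontal for it, which proves the claim. Choose $g\in\Gamma$ for $\pi$ as in (F2).

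\medskip\noindent\emph{Step 3: a curve meeting $F_t$ and $W_0$.}
Choose small balls $U,U'\subset B^\flat$ and holomorphic sections
$$U\ni c\mapsto(t(c),x(c))\in Y,\qquad U'\ni c'\mapsto y(c')\in W_1\setminus W_0'$$
of the projections to $B$. We may assume that \eqref{eq:transverse} holds at $(t(c),x(c))$, that $\pi_j(x(c))\in B_j^\sharp$, and that $W_0$ is smooth at $y(c')$. Take $(b,b')\in U\times U'$ very general, and put
$$E=\tau_b\,d\pi(T_{x(b)}F_{t(b)})\subset V_b,\qquad
E'=\tau_{b'}^{-1}(T_{y(b')}W_0\cap V_{b'})\oplus V_{b'}.$$
These define algebraic subbundles of $T_{X_0}$ along $A_b$ and $A_{b'}$; the second is the inverse image under $d\pi$ of a subspace of $T_{b'}B$. Their ranks are $k$ and $2n-k$, because $d\pi$ is injective on $T_{x(b)}F_{t(b)}$ and surjective on $T_{y(b')}W_0$.

Consider the following conditions on $\Pi\in\Omega|_{A_b\times A_{b'}}$, with $v$ as in \eqref{eq:plane}:
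\begin{enumerate}[(a)]
\item $\Pi\cap(V_b\oplus V_{b'})=0$;
\item $\Pi\cap(E\oplus E')=0$;
\item the vector $\tau_b\,d\pi(v)\in V_b\subset T_{x(b)}X_0$ has admissible image under each $d\pi_j$.
\end{enumerate}
Each of them holds on a nonempty Zariski open subset of this irreducible variety. For (a) and (b) this is Proposition \ref{prop:density}(1). For (c) it follows from Lemma \ref{lem:teeth}(1), since $d\pi_j$ is an isomorphism on $V_b$ by \eqref{eq:transverse}. By Proposition \ref{prop:density}(2), some $\gamma Q$ with $\gamma\in\Gamma$ has a point over $(b,b')$ whose tangent space $\Pi$ satisfies all three. By (a), a neighbourhood of this point is the image of a local section $\zeta$ of $\pi\times\pi$.

We now solve
\begin{equation}\label{eq:solve}
\big(g^m(x(c)),\,g^m(y(c'))\big)=\zeta(c,c').
\end{equation}
A lift $\theta\in\RR^{4n}$ of $(a(c),a(c'))$ is a real coordinate system near $(b,b')$. Let $\theta_0$ be its value at $(b,b')$. Equation \eqref{eq:solve} reads $m\theta\equiv\psi(\theta)$ modulo $\ZZ^{4n}$, for a continuous function $\psi$ independent of $m$. Let $\lambda_m\in\ZZ^{4n}$ be a point nearest to $m\theta_0$. The map $\theta\mapsto(\psi(\theta)+\lambda_m)/m$ sends a small closed ball around $\theta_0$ into an $O(1/m)$-neighbourhood of $\theta_0$. By Brouwer's theorem, \eqref{eq:solve} has solutions $(c_m,c_m')$ for large $m$, and they tend to $(b,b')$.

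By \eqref{eq:shear}, the spaces $dg^m(T_{x(c_m)}F_{t(c_m)})$ and $dg^m(T_{y(c'_m)}W_0)$ converge to $E$ and $E'$. So by (b), for large $m$ the translate $g^{-m}\gamma Q$ meets $F_{t(c_m)}\times W_0$ transversally at $(x(c_m),y(c_m'))$. Again by \eqref{eq:shear}, the tangent line at $x(c_m)$ of the corresponding rational curve converges to the line spanned by $\tau_b\,d\pi(v)$. By (c), its image under each $d\pi_j$ is admissible for large $m$.

Fix such an $m$, put $t=t(c_m)$, and let $f_0:(C_0,p,p')\to X_0$ be this two-pointed curve. It belongs to $g^{-m}\gamma R$, so its class is congruent to $\beta$ modulo $\mu N^\vee$.

\medskip\noindent\emph{Step 4: correcting the class.}
Fix $K\geq0$ with $K+49\equiv0\pmod\mu$. Apply Lemma \ref{lem:teeth}(2) to $f_0$ near $p$. It gives $m_0$ with the following property: for each $j$ and each $|m|\geq m_0$, there are at least $K+50$ points of $C_0$ at which a curve of $g_j^mR$ can be attached, at a point of $P^\circ$, so that the two tangent vectors pair nontrivially under $\sigma$. We may therefore attach in this way any list of $K+48$ curves from these families, at distinct points of $C_0\setminus\{p,p'\}$.

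First attach $K$ curves from families $g_1^mR$ with $g_1^m\in\Gamma$ and $m\geq m_0$. Let $\beta_1$ be the class of the curve obtained so far. Then $\beta_1+48\beta\equiv(K+49)\beta\equiv 0$ modulo $\mu N^\vee$, so $\beta_1+48\beta\in\bigoplus_j2\ZZ e_j$. Since $h$ is a positive rational combination of the $e_j$, for large and divisible $\lambda$ we have
$$\lambda h=\beta_1+48\beta+\sum_{j=1}^3M_je_j,$$
where the $M_j$ are even integers as large as we like.

Put $r=\lfloor\sqrt{M_j/8}\rfloor$. By the four squares theorem, $M_j-8r^2=2(a_1^2+\dots+a_4^2)$ with $a_i=O(\sqrt r)$. Hence $M_j=\sum_{i=1}^8m_{ij}^2$, where the $m_{ij}$ are the eight numbers $r\pm a_1,\dots,r\pm a_4$. They exceed $m_0$ when $\lambda$ is large. Attach one curve from each of the $48$ families $g_j^{\pm m_{ij}}R$. By \eqref{eq:classes}, the resulting stable map $f$ has class $\lambda h$. This gives (1) and (3).

\medskip\noindent\emph{Step 5: rigidity.}
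Consider a deformation of $f$ in $X_0$ over a disc that keeps condition (1). By Lemma \ref{lem:node} all nodes persist. Each component stays in its translate of $R$, because $R$ is open in the reduced space of stable maps. The two-pointed component $f_0$ is constant, by the transversality in Step 3. At each node, $C_0$ is transverse to the corresponding translate of the immersion $u|_{P^\circ}$, whose tangent space is the orthogonal of the attached curve. So the point of attachment and the attached curve are constant too. This proves (2).
\end{proof}

\subsection*{Proof of Theorem \ref{mainthm2}}
Let $Z$ be the subvariety swept out by the $F_t$. Let $S'$ be the Zariski closure over $k_0$ of the point $(Z,W,W')$ in the threefold fibre product of the relative Hilbert scheme of $\cX/S$. Let $\cT$ be the closure over $k_0$ of $(Z,W,W',F_t)$ in the fourfold product, for a very general $t\in T$. Both varieties are irreducible. The maps $\cT\to S'\to S$ are projective and surjective, and $\cT$ contains $T$.

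Choose a point of $S'$ over $s_0$. It gives subschemes $Z_0,W_0,W_0'$ of $X_0$, and the fibre $T_0$ of $\cT$ over it parametrizes subschemes $F_t\subset X_0$. Their union is the support of $Z_0$. Indeed, the union of the members of $\cT$ is closed in $\cX\times_SS'$, is defined over $k_0$, and has generic fibre $Z$. The classes of $Z_0$ and $W_0$ are obtained from those of $Z$ and $W$ by a parallel transport that preserves $h$ and $q$. By \eqref{eq:wide}, both $Z_0$ and $W_0$ have a horizontal component. Let $t_0\in T_0$ and $f$ be given by Proposition \ref{prop:comb}.

Put $\delta=\dim\Def(X_0,h)=\dim\Def(X_0)-1$. Let $\mathcal M$ be the reduced germ at $f$ of the space of two-pointed genus zero stable maps to the fibres of the Kuranishi family of $X_0$. By the standard deformation estimate, as in \cite{Ran95,CMP24}, each component of $\mathcal M$ has dimension at least
$$(2n-3)+2+\dim\Def(X_0)=2n+\delta.$$
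The class of $f$ is a multiple of $h$, so $\mathcal M$ lies over $\Def(X_0,h)$. Evaluation maps $\mathcal M$ to the fibre square of the universal family over $\Def(X_0,h)$, which is smooth of dimension $4n+\delta$. Let $\cF$ and $\cW$ be the universal families over $\cT$ extending $F_t$ and $W$. Near $t_0$, the space $\cF\times_\cT\cW$ maps to the same fibre square, and it has pure dimension $2n+\dim\cT$. So the fibre product of these two maps has dimension at least
$$(2n+\delta)+(2n+\dim\cT)-(4n+\delta)=\dim\cT$$
at the point defined by $f$. By Proposition \ref{prop:comb}(2), this point is isolated in the fibre over $t_0$. Hence the germ of the fibre product is finite over $\cT$, and its image contains a nonempty Euclidean open subset of $\cT$. Near $f$, the second marked point stays outside the family extending $W'$.

Consider the set of points of $\cT$ at which $F_t$ is joined to $W\setminus W'$ by a stable map of the same degree as $f$. It is constructible and defined over $k_0$, and we have shown that it is Zariski dense. So it contains a dense open subset defined over $k_0$, and hence the general point of $T$. By properness of the space of stable maps, every $F_t$ is then joined to $W$. The last assertion is the case where $k=n$ and $T$ is a point, by Lemma \ref{lem:wide}. \qed

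\subsection*{Proof of Theorem \ref{mainthm}}
By Lemma \ref{lem:wide}, both $Z$ and $W$ are wide. Cutting $W$ with general members of $|mh|$ for large $m$, we get a wide subvariety of $W$ of dimension $2n-k$. The Hilbert scheme has countably many components, and constant cycle members form countably many closed subsets of it. So $Z$ is swept out by an irreducible family of $k$-dimensional constant cycle subvarieties $F_t$. By Theorem \ref{mainthm2}, each $F_t$ is joined to $W$. Hence a general point of $Z$ is rationally equivalent to a point of $W$. The points with this property form a countable union of closed subsets of $Z$, so all points of $Z$ have it.

Voisin subvarieties are coisotropic, so (2) follows. For (1), take $k=n$ and note that an orbit of dimension $n$ contains a Lagrangian constant cycle subvariety. \qed

\section{Applications: Density and smooth Lagrangian subvarieties}

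The first application extends the density results of \cite{Voi15,LZ22} beyond moduli spaces.

\begin{corollary}\label{cor:dense}
Let $X$ be as in Theorem \ref{mainthm}. If $X$ contains a Voisin subvariety of codimension $k\geq 1$, then the Voisin subvarieties of codimension $k$ are Zariski dense in $X$.
\end{corollary}
\begin{proof}
Let $Z$ be such a subvariety. Choose the family $\cF\to T$ of constant cycle subvarieties so that $\cF\to Z$ is generically finite; then $\dim T=2n-2k$. Let $Y\subsetneq X$ be closed. The pairs $(t,y)$ with $y$ joined to $F_t$ form countably many subvarieties of $T\times X$. Consider those that dominate $T$ and do not lie in $T\times Y$. Suppose that all of them have general fibre of dimension less than $k$. Then for a very general complete intersection $W$ of codimension $k$ and a very general $t$, the subvariety $F_t$ is not joined to $W\setminus Y$. This contradicts Theorem \ref{mainthm2}.

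After cutting with hyperplanes, we obtain a subvariety $E\not\subset T\times Y$ which dominates $T$, has $k$-dimensional general fibre, and consists of such pairs. The two projections from $\cF\times_TE$ to $X$ give rationally equivalent points. By Mumford's theorem, the pull-backs of $\sigma$ to $\cF$ and to $E$ come generically from the same two-form on $T$. This form is nondegenerate, since $\sigma|_Z$ has rank $2n-2k$.

Let $Z'\not\subset Y$ be the image of $E$ in $X$. Then $\sigma|_{Z'}$ has rank $2n-2k$, and its kernel contains the tangent spaces of the $k$-dimensional constant cycle subvarieties $E_t$. So $\dim Z'\geq 2n-k=\dim E$, and $Z'$ is a Voisin subvariety of codimension $k$.
\end{proof}

For smooth Lagrangian subvarieties, the assumption that $X$ is very general can be weakened.

\begin{corollary}
Let $X$ be any projective hyper-K\"ahler manifold of dimension at least four, with Picard number one and $b_2(X)\geq6$. Then any two smooth Lagrangian subvarieties of $X$ are joined. If both are constant cycle subvarieties, they define the same class in $\CH_0(X)$.
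\end{corollary}
\begin{proof}
The kernel of the restriction of $\rH^2(X,\QQ)$ to a Lagrangian subvariety is a Hodge substructure containing $\sigma$, so it is $h^\perp$. By \cite{Voi92}, both subvarieties then deform over a neighbourhood of $X$ in $\Def(X,h)$. They are joined on very general fibres by Theorem \ref{mainthm2}. For each degree, the locus where they are joined by a stable map of that degree is a closed analytic subset. By Baire's theorem, one of these loci is the whole neighbourhood.
\end{proof}

\begin{remark}\label{rem:open}
Let $X$ be as in Theorem \ref{mainthm}, and let $Z$ be a Voisin subvariety of codimension $n-i$. The image of $\CH_0(Z)$ is contained in $\rS_i\CH_0(X)$. They are equal for $i=0$ by Theorem \ref{mainthm}, and for $i=n-1$ because $Z$ is then ample and meets every curve. For $0<i<n-1$, Theorem \ref{mainthm2} shows that the image contains the classes of all $(n-i)$-dimensional constant cycle subvarieties which move in a family sweeping out a wide subvariety. Our argument does not reach the others, whose limits may lie in a proper $\Gamma$-invariant subvariety of $X_0$. So we do not obtain equality in this range. Nor does the argument construct Voisin subvarieties, or identify the class in Theorem \ref{mainthm}(1) with a multiple of $h^{2n}$.
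\end{remark}

\end{document}
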